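\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\def\d{\partial}
\def\ep{\epsilon}
\def\vfi{\varphi}
\def\si{\sigma}
\newcommand{\bR}{\mathbb R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Optimal regularity and the shape of facets\\ in the Mosolov problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We consider the steady flow of a Bingham fluid along a pipe. We show that the boundary of each facet, or rigid zone, is a locally finite union of analytic arcs, which meet only tangentially. We also determine the optimal interior regularity. The velocity is $C^{1,2/3}$, its level lines are $C^{1,1/2}$, and the stress is $C^{0,1/3}$ up to the yield surface. For a Herschel--Bulkley fluid with exponent $p\ge 5/3$ the optimal H\"older exponent of the gradient is $\frac{2}{3(p-1)}$, while for $p<5/3$ the velocity is $C^2$. The main tool is a family of saddle-shaped solutions whose flux maps the facet bijectively onto the unit disc.

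\section{Introduction}
We study the equation
\begin{equation}\label{eq}
-\Div\Big(\frac{\nabla u}{|\nabla u|}+|\nabla u|^{p-2}\nabla u\Big)=f\qquad\hbox{in }\Omega\subset\bR^2,
\end{equation}
where $\Omega$ is open, $1<p<\infty$ and $f$ is a constant. It has two sources: a) viscoplastic flow in a pipe with cross-section $\Omega$, where $u$ is the velocity and $f$ the pressure drop, see \cite{MM1}, \cite{MM2}, \cite{DL}; b) crystal surfaces below the roughening temperature, where $p=3$, see \cite{Sp}. The case $p=2$ describes a Bingham fluid and is known as the Mosolov problem. Positive coefficients in front of the two terms can be removed by scaling.

Solutions have facets, i.e. regions where they are constant. As $\nabla u$ tends to zero, the diffusion along level lines becomes infinitely stronger than the diffusion across them. Two basic questions arise. How smooth is the boundary of a facet? What is the best regularity of $u$ across it?

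The earlier work is of two kinds.\\
1) Results on all solutions. Mosolov and Miasnikov, \cite{MM1}, \cite{MM2}, studied the existence and geometry of rigid zones. Brezis, \cite{Br}, proved $H^2$ regularity for $p=2$. The gradient is known to be continuous, see \cite{FS}, \cite{DS} for planar problems, \cite{GT} for convex solutions, and Tsubouchi, \cite{T1}, \cite{T2}, for any dimension. Its H\"older continuity, with any exponent, is listed as open in \cite{T3}. We know of no regularity theorem for the free boundary of a general solution.\\
2) Special solutions. For $f=0$ the hodograph transformation makes (\ref{eq}) linear, and particular flows have been found in this way, see \cite{En}, \cite{Cr}. Related transformations give the optimal regularity of planar $p$-harmonic functions, \cite{IM}, and the cusped facets of dimer models, \cite{KO}.

We answer both questions in the interior of $\Omega$, the first for $p=2$ and the second for all $p$.

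Our construction has an analogue in the work of Kielak, Mucha and Rybka, \cite{KMR}, who studied the one-dimensional total variation flow. They treat the flux ${\rm sgn}\,u_x$ as a genuine function. On an essential facet it runs exactly once through $[-1,1]$, and integrating the equation over the facet gives a balance law. These explicit profiles dictate the regularity of solutions, which turn out to be classical up to finitely many exceptional points. We build a planar counterpart of an essential facet: a curvilinear quadrangle on which the flux runs exactly once through the unit disc. We do so by taking the flux as the independent variable.

We then show that a solution of (\ref{eq}) with small gradient cannot agree to second order with a very small solution of this type. The argument counts sign changes. It is borrowed from Finn and Osserman, \cite{FO}, who compared minimal graphs with Scherk's surface. The result is a sharp pointwise bound on $D^2u$, which in turn permits us to study the free boundary in coordinates given by the level lines.

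Section 2 contains the statements. The saddle solutions are constructed in Section 3 and used in Section 4. Section 5 deals with the boundaries of facets. In Section 6 we show that the exponents are optimal.

\section{The flux and the main results}

\begin{definition}
A function $u\in W^{1,p}_{loc}(\Omega)$ is a {\it solution} of (\ref{eq}) if there is a measurable field $z$ with $|z|\le1$ and $z\cdot\nabla u=|\nabla u|$ a.e., such that the {\it flux} $\si=z+|\nabla u|^{p-2}\nabla u$ satisfies $-\Div\si=f$ in distributions.
\end{definition}

Solutions are local minimizers of $\int|\nabla u|+\frac1p|\nabla u|^p-fu$. By \cite[Theorem 1.1]{T1}, every solution belongs to $C^1(\Omega)$. Hence it is analytic in the open set $\Omega_+=\{\nabla u\neq0\}$. We write $X=(x,y)$, $e(\theta)=(\cos\theta,\sin\theta)$, $e^\perp=e'(\theta)$, and
$$
m=|\nabla u|,\qquad q=p-1,\qquad s=m^q .
$$
In $\Omega_+$ we set $\nu=\nabla u/m=e(\theta)$ and $\tau=e^\perp(\theta)$, so that $\si=(1+s)\nu$. Subscripts $\nu$, $\tau$ denote directional derivatives. The equation and the symmetry of $D^2u$ read
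\begin{equation}\label{sys}
s_\nu+(1+s)\theta_\tau=-f,\qquad s_\tau=qs\,\theta_\nu\qquad\hbox{in }\Omega_+ .
\end{equation}

\begin{definition}
A {\it facet} is a connected component of the interior of $\{\nabla u=0\}$. The {\it level lines} of $u$ are the sets $\Gamma_t^+=\Omega\cap\d\{u>t\}$ and $\Gamma_t^-=\Omega\cap\d\{u<t\}$.
\end{definition}

If $u=t$ on a facet, then its boundary in $\Omega$ is contained in $\Gamma^+_t\cup\Gamma^-_t$. Here are our results. We put $\alpha_p=\frac{2}{3(p-1)}$.

\begin{theorem}\label{th1}
Let $1<p<\infty$ and let $u$ be a solution of (\ref{eq}). For each compact $K\subset\Omega$ there is $C$ such that
\begin{equation}\label{main}
|s_\tau|\le C,\qquad |s_\nu|+|\theta_\tau|\le Cs^{-1/2}\qquad\hbox{in }K\cap\Omega_+ .
\end{equation}
The field $s^{3/2}\nu$, extended by zero, is locally Lipschitz in $\Omega$. Moreover, $u\in C^{1,\alpha_p}_{loc}(\Omega)$ if $p\ge5/3$, and $u\in C^2(\Omega)$ if $p<5/3$.
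\end{theorem}

\begin{theorem}\label{th2}
Let $p=2$, let $u$ be a solution of (\ref{eq}) and let $t\in\bR$.\\
(a) The sets $\Gamma^\pm_t$ are embedded curves of class $C^{1,1/2}$. The flux extends from $\Omega_+$ to a locally $C^{0,1/3}$ field on $\Omega\cap\overline{\Omega_+}$.\\
(b) A set of points, locally finite in $\Omega$, divides $\Gamma_t^\pm$ into analytic arcs. On each of them one of the following holds:
\begin{quote}
(i) $\nabla u\ne0$;\\
(ii) $\nabla u=0$, and $\sqrt{|u-t|}$ extends analytically from the side $\{\pm(u-t)>0\}$ across the arc, with nonzero gradient;\\
(iii) $\nabla u=0$, and the arc lies on a circle of radius $1/|f|$ (on a line if $f=0$).
\end{quote}
(c) At a common point the curves $\Gamma_t^+$ and $\Gamma_t^-$ are tangent, and in a neighborhood of it their intersection is connected.

In particular, the boundary of a facet in $\Omega$ is a locally finite union of analytic arcs and their endpoints, and the arcs meet at $C^1$ junctions or at cusps.
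\end{theorem}

None of the exponents can be improved, whatever the pressure drop.

\begin{theorem}\label{th3}
For all $p$ and $f$ there are a solution $u$ in a smooth domain and an interior point $X_0$, on the boundary of a facet, such that
$$
\limsup_{X\to X_0}\,|\nabla u(X)|\,|X-X_0|^{-\alpha_p}>0 .
$$
For $p=2$ this solution shows that the exponents $1/2$ and $1/3$ in Theorem \ref{th2} are optimal.
\end{theorem}

All the statements are local. We impose no boundary conditions, and the examples are not constant on the boundary. We do not claim that the number of facets is finite.

We shall use the comparison principle in the following form. It holds regardless of facets.

\begin{lemma}\label{comp}
Let $u,v\in C^1(\overline D)$ be solutions in a bounded smooth domain $D$. Then each component $G$ of $D\cap\{u\ne v\}$ has a boundary point on $\d D$ at which $u\neq v$.
\end{lemma}
{\it Proof.} Otherwise $u=v$ on $\d G$, and we may test both equations with $(u-v)1_G$. The field $z$ is monotone in the gradient and $|\nabla u|^{p-2}\nabla u$ is strictly monotone. Thus $\nabla u=\nabla v$ in $G$, so $u=v$ in $G$, a contradiction. \qed

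\section{Saddle solutions}

In this section constants depend only on $p$ and $f$. For $c=(c_1,c_2)\in\bR^2$ we set
$$
Y(\theta)=Y_c(\theta)=c_1\cos2\theta+c_2\sin2\theta,\qquad\hbox{so that}\quad Y^2+\tfrac14Y'^2=|c|^2 .
$$
Values of the flux are denoted by $\zeta$. For $|\zeta|\ge1$ we write $\zeta=(1+s)e(\theta)$.

\begin{theorem}\label{saddle}
There are $s_0,\ep_0,\kappa,C>0$ with the following property. For $0<|c|\le\ep_0$ there is a solution $v_c\in C^1(\overline{D_c})$ in a smooth Jordan domain $D_c$, whose flux is a homeomorphism of $\overline{D_c}$ onto $\{|\zeta|\le1+s_0\}$. Its inverse $\Phi_c$ satisfies:\\
(a) $\Phi_c$ has Lipschitz constant at most $C|c|$, and it is an analytic diffeomorphism for $0<s\le s_0$;\\
(b) $v_c\circ\Phi_c=0$ for $|\zeta|\le1$, and $\|v_c\circ\Phi_c-\kappa Y_c\|_{C^1}\le C|c|^2$ on the circle $s=s_0$;\\
(c) for any $s\in(0,s_0)$, any $\theta$ and any vector $a$ with $0<C|a|\le\ep_0$, there is $c$ such that $0<|c|\le C|a|$ and $\d_s\Phi_c(s,\theta)=a$.
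\end{theorem}

In the plane $\tr M^{-1}=\tr M/\det M$. Hence, for the inverse $\Phi$ of the flux, the equation $-\Div\si=f$ becomes
\begin{equation}\label{inv}
\tr D\Phi+f\det D\Phi=0 .
\end{equation}
We solve it first outside, then inside the unit disc.

For $s\ge0$ we look for $\Phi$ in the form suggested by the Legendre transform,
\begin{equation}\label{ans}
\Phi=(\lambda+qs\lambda_s)\,e+\lambda_\theta\,e^\perp,\qquad\lambda=\lambda(s,\theta).
\end{equation}
Then $\Phi_s=Ae+Be^\perp$ and $\Phi_\theta=qsB\,e+Q\,e^\perp$, where
$$
A=p\lambda_s+qs\lambda_{ss},\qquad B=\lambda_{s\theta},\qquad Q=\lambda+\lambda_{\theta\theta}+qs\lambda_s .
$$
Equation (\ref{inv}) takes the form
\begin{equation}\label{fuchs}
(1+s)A+Q+f(AQ-qsB^2)=0 .
\end{equation}
Eliminating $Q$, we find
\begin{equation}\label{jac}
(1+s)\det D\Phi=-\frac{(1+s)A^2+qsB^2}{1+fA}.
\end{equation}
We prescribe $\lambda(0,\theta)=c_0+Y_c(\theta)$, where $c_0=O(|c|^2)$ is the small root of
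\begin{equation}\label{bal}
2c_0+f\big(c_0^2-\tfrac32|c|^2\big)=0 .
\end{equation}
We shall see that (\ref{bal}) is the equation integrated over the facet.

\begin{lemma}\label{outer}
For small $s$ and $c$ this problem has a solution which is $2\pi$-periodic in $\theta$ and analytic in $(s,\theta,c)$. In every $C^k$ norm,
$$
\lambda=P(s)Y_c(\theta)+O(|c|^2),\qquad\hbox{where}\quad P(0)=1,\quad P'(0)=3/p .
$$
\end{lemma}
{\it Proof.} We solve (\ref{fuchs}) for $A$ and put $s=r^2$. This gives
\begin{equation}\label{epd}
\lambda_{rr}+\frac{p+1}{p-1}\,\frac{\lambda_r}{r}=\frac{f\lambda_{r\theta}^2-4Q/q}{1+r^2+fQ},\qquad Q=\lambda+\lambda_{\theta\theta}+\tfrac q2r\lambda_r .
\end{equation}
We require $\lambda_r=0$ at $r=0$ and subtract the initial datum from $\lambda$. Near $(r,\theta,c)=(0,\theta_0,0)$ there is a unique formal power series solution. Its coefficient of $r^j$, $j\ge2$, is the coefficient of $r^{j-2}$ on the right-hand side divided by $j(j-1+\frac{p+1}{p-1})$.

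Without the singular term the divisor would be $j(j-1)$, which is smaller. Hence the series is majorized by the solution of the problem in which the singular term is dropped and the right-hand side is replaced by its majorant. That series converges by the Cauchy--Kovalevskaya theorem.

By uniqueness, the local solutions patch together to a periodic one. It is even in $r$, because (\ref{epd}) is invariant under $r\mapsto-r$. So it is analytic in $s$. It vanishes for $c=0$, and its part linear in $c$ solves $(1+s)A+Q=0$ with datum $Y_c$. By uniqueness again this part is $P(s)Y_c$, where $(1+s)(pP'+qsP'')+qsP'=3P$. \qed

\medskip
We fix $s_0$ so small that on $[0,s_0]$ we have $P'>0$, $pP'+qsP''>0$ and $\tilde P:=P+qsP'<4P$. Since
$$
(A,B)=\big((pP'+qsP'')Y_c,\;P'Y_c'\big)+O(|c|^2),
$$
the map $c\mapsto(A,B)$ is a diffeomorphism near $c=0$, uniformly in $(s,\theta)$. This gives property (c). It also shows that $(A,B)\ne0$ for small $c\ne0$. By (\ref{jac}), $\det D\Phi<0$ for $0<s\le s_0$. At $s=0$ we have
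\begin{equation}\label{edge}
Q=c_0-3Y,\qquad p\lambda_s=A=-\frac{Q}{1+fQ}.
\end{equation}
So $\det D\Phi<0$ there too, except at the four zeros of $Q$, which are simple. We call them the {\it exceptional points}.

Next we fill in the facet.

\begin{lemma}\label{inner}
For small $c\neq0$, the map $\Phi$ extends from the unit circle to a solution of (\ref{inv}) in the closed unit disc, with $C^2$ norm $O(|c|)$. Its Jacobian is negative away from the exceptional points.
\end{lemma}
{\it Proof.} Let $\zeta=re(\theta)$ and let $L=\nabla^\perp\Psi=-r^{-1}\Psi_\theta\,e+\Psi_r\,e^\perp$, where $\Psi=\frac18(r^2+r^6)Y'(\theta)$. This is a divergence-free polynomial field. It equals $Ye+Y'e^\perp$ for $r=1$, so $L+c_0\zeta$ has the required boundary values. We compute
\begin{equation}\label{detL}
-\det DL=\tfrac1{16}(1+15r^4)(1-r^4)\,Y'^2+\tfrac14(1+5r^4)^2\,Y^2 .
\end{equation}
The mean value of this function over the disc is $\frac32|c|^2$.

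We seek $\Phi=L+c_0\zeta+V$ with $V=0$ on the circle. Equation (\ref{inv}) reads
$$
\Div V=-2c_0-f\det D(L+c_0\zeta+V).
$$
The integral of a Jacobian depends only on boundary values. Thus, by (\ref{bal}), the right-hand side has mean zero for every such $V$. The divergence has a bounded linear right inverse, from $C^{1,1/2}$ functions of mean zero to $C^{2,1/2}$ fields vanishing on the boundary, see \cite[Theorem 2]{DM}. The contraction principle in the ball $\|V\|_{C^{2,1/2}}\le|c|$ gives a solution with $\|V\|_{C^{2,1/2}}\le C|c|^2$.

On the circle $\Phi_\theta=Qe^\perp$, so $Q$ is an eigenvalue of $D\Phi$. Then (\ref{inv}) yields $\det D\Phi=-Q^2/(1+fQ)$ there. The function (\ref{detL}), divided by $|c|^2$, is independent of $c$ up to a rotation. It is positive on the closed disc except at four boundary points, where its radial derivative is negative. The function $-|c|^{-2}\det D\Phi$ differs from it by $O(|c|)$ in $C^1$ and is nonnegative on the circle. Hence it is positive in the open disc. \qed

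\medskip
{\it Proof of Theorem \ref{saddle}.} We first show that $\Phi$ is injective. On the circle $s=s_0$ we have $\Phi=\tilde PYe+PY'e^\perp+O(|c|^2)$. This curve winds $-1$ times around the origin, and
$$
\det(\Phi,\Phi_\theta)=\tilde P(\tilde P-4P)Y^2-P(\tilde P-P)Y'^2+O(|c|^3)<0 .
$$
So it is a smooth star-shaped Jordan curve. Let $D_c$ be its interior.

Away from the exceptional points $\Phi$ is locally bi-Lipschitz and reverses orientation. In particular its fibers are countable. Around an exceptional point we can thus find arbitrarily small circles avoiding the fiber of that point. The corresponding degree is not zero, since nearby regular values are attained and all preimages count with the same sign. Hence $\Phi$ is open in $\{|\zeta|<1+s_0\}$. By the degree formula, almost every point of $D_c$ has one preimage and almost every point outside $D_c$ has none. Together with openness, this shows that $\Phi$ is a homeomorphism onto $\overline{D_c}$.

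We define $v_c$ by $v_c\circ\Phi=0$ for $|\zeta|\le1$, and $v_c\circ\Phi=qs^{p/q}\lambda_s$ for $s\ge0$. Then
$$
d(v_c\circ\Phi)=s^{1/q}(A\,ds+qsB\,d\theta)=s^{1/q}\,e\cdot d\Phi .
$$
So $\nabla v_c=s^{1/q}e$ for $s>0$, and $v_c\in C^1(\overline{D_c})$. Thus $\Phi^{-1}$ has the form required of a flux of $v_c$. It is bounded, and away from four points it is locally Lipschitz with divergence $-f$. Hence $v_c$ is a solution. Properties (a) and (b) follow from the two lemmas, with $\kappa=qs_0^{p/q}P'(s_0)$. \qed

\section{The regularity of the gradient}

The next lemma is the central step of the paper.

\begin{lemma}\label{key}
There is $\eta=\eta(p,f)>0$ with the following property. Let $u$ be a solution in $B_R(X_1)$, where $R\le1$. Suppose that $m\le\eta$ in this ball, $m(X_1)>0$, and the matrix $N=D\si(X_1)$ is invertible. Then $|N^{-1}\nu(X_1)|\ge\eta R$.
\end{lemma}
{\it Proof.} Suppose the contrary. We write $\si(X_1)=\zeta_1=(1+s_1)e(\theta_1)$; for small $\eta$ we have $s_1<s_0$.

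{\it Step 1.} By Theorem \ref{saddle}(c) there is $c$ with $0<|c|\le C\eta R$ and $D\Phi_c(\zeta_1)\nu=N^{-1}\nu$. Let $\mu=qs_1/(1+s_1)$. In the basis $(\nu,\tau)$, both matrices $M=N^{-1}$ and $M=D\Phi_c(\zeta_1)$ satisfy
$$
M_{12}=\mu M_{21},\qquad \tr M+f\det M=0 .
$$
For $N^{-1}$ this follows from (\ref{sys}). Since $1+fM_{11}\neq0$, these relations determine $M$ from its first column. So the two matrices are equal.

We translate $v_c$ so that $\Phi_c(\zeta_1)$ is moved to $X_1$, and we add a constant so that it agrees with $u$ there. We call the result $v$ and its domain $D$. For small $\eta$ we have $\overline D\subset B_R(X_1)$. In $\Omega_+$ the gradient is a smooth function of the flux. Hence $w=u-v$ vanishes at $X_1$ together with its first and second derivatives.

{\it Step 2.} We parametrize $\d D$ by $\theta$. By Theorem \ref{saddle}(a), the $C^1$ norm of $u-u(X_1)$ as a function of $\theta$ is at most $C\eta|c|$. Integrating in $s$ from $0$ to $s_1$, we also get $|v_c(\Phi_c(\zeta_1))|\le C\eta|c|$. By Theorem \ref{saddle}(b),
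$$
\|w+\kappa Y_c\|_{C^1}\le C\eta|c|\qquad\hbox{on }\d D .
$$
So for small $\eta$ the function $w$ has exactly four zeros on $\d D$, and it is positive on exactly two arcs. By Lemma \ref{comp}, the set $D\cap\{w>0\}$ has at most two components.

{\it Step 3.} The function $w$ does not vanish identically near $X_1$. Indeed, consider the points of the connected set $\{\nabla v\ne0\}$ near which $w\equiv0$. They form an open subset. It is also relatively closed, because at a limit point $\nabla u=\nabla v\ne0$ and both functions are analytic. If it were not empty, then $w$ would vanish on $\d D$.

Near $X_1$ the analytic function $w$ solves a linear homogeneous elliptic equation with smooth coefficients. After a linear change of variables, its leading Taylor term is a harmonic polynomial of some degree $j$, and $j\ge3$ by Step 1. So there are $2j$ short open segments issuing from $X_1$ on which $w$ is alternately positive and negative.

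By Step 2, two of the positive segments lie in one component of $D\cap\{w>0\}$. Joining them there, we get a Jordan curve in $D$ on which $w\ge0$, and which near $X_1$ consists of $X_1$ and these two segments. It encloses the initial part of a negative segment, hence a whole component of $\{w<0\}$. This contradicts Lemma \ref{comp}. \qed

\medskip
{\it Proof of Theorem \ref{th1}.} The set $K\cap\{m\ge\eta/2\}$ is compact in $\Omega_+$, so (\ref{main}) holds there. By continuity of $\nabla u$, there is $R\le1$ such that $m\le\eta$ in the ball of radius $R$ about any other point of $K$. At such a point of $\Omega_+$ we put $\beta=(1+s)\theta_\nu$, $\gamma=(1+s)\theta_\tau$ and $\mu=qs/(1+s)$. By (\ref{sys}),
$$
N=\begin{pmatrix}-f-\gamma&\mu\beta\\ \beta&\gamma\end{pmatrix},\qquad -\det N=\gamma^2+f\gamma+\mu\beta^2 .
$$
Lemma \ref{key} gives $|\det N|\le(\eta R)^{-1}(\beta^2+\gamma^2)^{1/2}$, which is trivially true if $\det N=0$. Hence
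$$
\gamma^2+\mu\beta^2\le C(\beta^2+\gamma^2)^{1/2}\le C\mu^{-1/2}(\gamma^2+\mu\beta^2)^{1/2}.
$$
So $\gamma^2+\mu\beta^2\le C/\mu$. In view of (\ref{sys}), this is (\ref{main}).

It follows that $V=s^{3/2}\nu$ has bounded derivatives in $K\cap\Omega_+$. Since $V$ is continuous and vanishes outside $\Omega_+$, it is locally Lipschitz. Finally, $\nabla u=|V|^{\alpha_p-1}V$. For $\alpha_p\le1$ this is an $\alpha_p$-H\"older function of $V$. For $\alpha_p>1$ it is a $C^1$ function of $V$ with zero derivative at the origin. As $V$ is smooth where it does not vanish, we then get $\nabla u\in C^1$. \qed

\section{The boundary of a facet}

From now on until the end of this section $p=2$, so $s=m$.

\begin{lemma}\label{lines}
Part (a) of Theorem \ref{th2} holds. The extension of $\nu$ is normal to the level lines, and $m$ is locally Lipschitz along them, uniformly in $t$.
\end{lemma}
{\it Proof. Step 1.} For a set $F$ let $\mu_F=\Div(1_F\si)+f1_F$. Let $E$ be $\{u>t\}$ or $\{u\ge t\}$. For smooth nondecreasing $\psi$ we have
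$$
\Div(\psi(u)\si)+f\psi(u)=(1+m)|\nabla\psi(u)| .
$$
Letting $\psi(u)\to1_E$, we see that $E$ has locally finite perimeter and $\mu_E\ge(1+m)|D1_E|$. If $F$ has locally finite perimeter, then mollification of $1_F$ gives $\mu_F\le(1+m)|D1_F|$. Hence, for a disc $B$ with $E\triangle F\Subset B\Subset\Omega$,
\begin{equation}\label{min}
\int_B(1+m)|D1_E|\le\int_B(1+m)|D1_F|+|f|\,|E\triangle F| .
\end{equation}
This implies $|D1_E|(B_r)\le Cr$ locally. Since $m\in C^{0,2/3}_{loc}$, it also implies
$$
|D1_E|(B_r)\le|D1_F|(B_r)+Cr^{5/3}\qquad\hbox{if }E\triangle F\Subset B_r .
$$

We use Tamanini's theorem, \cite{Ta}. For a planar set with this property, the support of $D1_E$ is a $C^1$ curve. If such sets $E_j$, with a common $C$, converge to $E$ in $L^1_{loc}$, and points $X_j$ of their curves converge to $X_0$, then $X_0$ lies on the curve of $E$ and the inner normals converge.

Let $X_j\in\Omega_+$ tend to $X_0\in\Omega$ and let $t=u(X_0)$. Along a subsequence, $\{u>u(X_j)\}$ converges to $\{u>t\}$ or to $\{u\ge t\}$. Thus $\nu(X_j)$ tends to the inner normal of that set. If the curves of both sets pass through $X_0$, their inner normals agree, because the sets are nested. So $\nu$ extends continuously to $\Omega\cap\overline{\Omega_+}$.

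{\it Step 2.} All level lines lie in $\overline{\Omega_+}$. We take a point of $\Omega\cap\overline{\Omega_+}$ as the origin and rotate so that $\nu(0)=(0,1)$. Then
\begin{equation}\label{cone}
|u_x|\le u_y/4\qquad\hbox{near }U=[-R,R]^2
\end{equation}
for some small $R\le1/2$. So the level lines in $U$ are graphs $y=h(x)$ with $|h'|\le1/4$, and they coincide with the curves of Step 1. By (\ref{main}), $m$ is Lipschitz along them.

Take an arc of such a graph over an interval $J$ of length $l$. Let $\ell$ be the affine function describing its chord, and let $H=\max_J|h-\ell|$. The oscillation of $m$ on the union of the arc and the chord is at most $C(l+H^{2/3})$. We replace the arc by the chord in (\ref{min}). By strict convexity of the length,
$$
H^2/l\le\int_J|h'-\ell'|^2\le Cl\,(l+H^{2/3}).
$$
Hence $H\le Cl^{3/2}$ and $\int_J|h'-\ell'|^2\le Cl^2$. Campanato's criterion gives a uniform $C^{1,1/2}$ bound for $h$.

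Two level lines near the origin are ordered. So their difference $g\geq0$ is bounded in $C^{1,1/2}$, which implies $|g'|\le Cg^{1/3}$ for $|x|\le R/2$. Thus $\nu$, and with it $\si=(1+m)\nu$, is of class $C^{0,1/3}$. \qed

\medskip
We now introduce level line coordinates. Replacing $(u,f)$ by $(-u,-f)$ if necessary, it is enough to study $\Gamma_t^+$. We may assume that $t=0$, $0\in\Gamma_0^+$, $m(0)=0$, that (\ref{cone}) holds and that $m\le1$ in $U$.

We have $u>0$ on the top side of $U$ and $u\le0$ on the bottom side. Let $T=[0,t_*]$, where $t_*\le1/8$ is positive and smaller than $u$ on the top side. If $\Gamma_0^-$ meets $\Gamma_0^+\cap U$, then $u<0$ on the bottom side. In that case we take $T=[-t_*,t_*]$, with $t_*$ also smaller than $-u$ on the bottom side.

For $|x|\le R$ and $t\in T$, the set $\{y: u(x,y)=t\}$ is a point or a segment. In the latter case $m=0$ on it, by (\ref{cone}). So $m$ is a continuous function of $(x,t)$. Where $m>0$, the level lines are given by a smooth function $y=h(x,t)$. We set
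$$
\nu=(-\sin\vfi,\cos\vfi),\qquad S=(1+m)\sin\vfi .
$$
Then $h_x=\tan\vfi$ and $h_t=1/u_y=1/(m\cos\vfi)$. In the variables $(x,t)$ we have $\d_\tau=-\cos\vfi\,\d_x$ and $\d_\nu=m\d_t-\sin\vfi\,\d_x$. Thus, on $\{m>0\}$, system (\ref{sys}) becomes
\begin{equation}\label{S}
S_x=mm_t+f,\qquad S_t=2m_t\sin\vfi-\frac{\cos^2\vfi+m}{m^2}\,m_x+\frac{f\sin\vfi}{m}.
\end{equation}

The first equation also holds across $\{m=0\}$. Indeed, let $\psi(x,t)$ be a test function. The inner variation of the energy along the $C^1$ field $(0,\psi(x,u))$ gives
$$
\int_U\big(S\psi_x-\tfrac12m^2\psi_t+f\psi\big)\,u_y\,dx\,dy=0,
$$
and $u_y\,dy=dt$. Suppose that $m(x,0)=0$ for $x\in(a,b)$. We average this equation over $(0,t)$ and let $t\to0$. If $\vfi^+$ is the value of $\vfi$ on $\Gamma^+_0$, we obtain
\begin{equation}\label{curv}
(\sin\vfi^+)'=f+\lim_{t\to0^+}\frac{m^2(\cdot,t)}{2t}\qquad\hbox{in }\mathcal D'(a,b).
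\end{equation}
The left-hand side is the curvature of $\Gamma_0^+$. This leads us to the quantity
$$
k=m/\sqrt t,\qquad t>0 .
$$

We first show that lower bounds on the gradient spread along level lines. The profile we use is that of Oldroyd's shear layer, \cite{Ol}, and we double the variables as in \cite{IL}. A level $t$ in the interior of $T$ is called {\it regular} if $m(\cdot,t)>0$ on $[-R,R]$.

\begin{lemma}\label{layer}
(a) Almost every level is regular.\\
(b) There is $\ep_1>0$ with the following property. Let $t_1<t_2$ be regular, $t_2-t_1\le\ep_1$, and let $\omega=\sqrt{(t-t_1)(t_2-t)}$. If $-R\le a<b\le R$ and $u_y\ge\omega$ on $\{a,b\}\times[t_1,t_2]$, then $u_y\ge\omega/2$ on $[a,b]\times[t_1,t_2]$.
\end{lemma}
{\it Proof.} (a) For each $x$ the function $u(x,\cdot)$ is $C^1$ and monotone. Its critical values form a null set, so $\int_Tdt/m\le\int_Tdt/u_y\le2R$. Hence $\int dx/m<\infty$ for a.e. $t$. Since $m$ is Lipschitz in $x$, such a level is regular.

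(b) Let $\ep=(t_2-t_1)/2$ and substitute $t=t_1+\ep+\ep\sin w$, $|w|\le\pi/2$. Then $dt/dw=\omega=\ep\cos w$. Put $H(x,w)=h(x,t)$. Where $m>0$, the first equation in (\ref{S}) reads
$$
\Big((1+H_x^2)^{-3/2}+\frac{\omega}{H_w}\Big)H_{xx}-\frac{2\omega H_x}{H_w^2}H_{xw}+(1+H_x^2)\Big(\frac{\omega H_{ww}}{H_w^3}+\frac{\ep\sin w}{H_w^2}\Big)=f .
$$
We divide by the coefficient of $H_{xx}$ and complete the square,
\begin{equation}\label{H}
H_{xx}+2\beta H_{xw}+\beta^2H_{ww}+\gamma H_{ww}=F .
\end{equation}
Here $\beta,\gamma,F$ are smooth functions of $(w,H_x,H_w)$ and $\gamma\ge0$. On the set $|H_x|\le1$, $1\le H_w\le2$, both $\beta$ and $F-f(1+H_x^2)^{3/2}$ are $O(\ep)$ in $C^1$.

Let $K=5|f|+1$ and $g(x)=2-\exp(K(x-R))$. Then $1\le g\le2$ and $g''=-K|g'|$. We maximize
$$
y_2-y_1-g(x)(w_2-w_1)
$$
over $a\le x\le b$ and $y_1\le y_2$ with $t_1\le u(x,y_i)\le t_2$, where $w_i$ is the value of $w$ at $(x,y_i)$.

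Suppose the maximum is positive. Then $y_1<y_2$. Also $a<x<b$, since $\d_yw=u_y/\omega\ge1$ for $x=a,b$. On the regular levels $t_1,t_2$ we have $\d_yw=+\infty$, so $-\pi/2<w_1\le w_2<\pi/2$. Differentiating in $y_i$ gives $u_y=\omega/g>0$ at both points. Hence $H$ is smooth there, $H_w=g$, and $d=w_2-w_1>0$.

The function $H(x,w_2)-H(x,w_1)-g(x)(w_2-w_1)$ has a local maximum. So the two values of $H_x$ differ by $g'd$, and $H_{ww}(x,w_2)\le0\le H_{ww}(x,w_1)$. Let $\beta_i,F_i$ be the values at the two points. We take the second derivative in the direction $(1,\beta_1,\beta_2)$ and use (\ref{H}). This yields
$$
F_2-F_1\le g''d+2g'(\beta_2-\beta_1).
$$
Therefore $-5|f||g'|d-C\ep d\le-K|g'|d$, that is $|g'|\le C\ep$. This is false for small $\ep$.

So the maximum is zero. Letting $y_2\to y_1$, we get $u_y\ge\omega/g\geq\omega/2$. \qed

\begin{lemma}\label{upper}
If $m(\cdot,0)=0$ on $[a,b]$, then $(x-a)(b-x)\,k$ is bounded on $[a,b]\times(0,t_*]$.
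\end{lemma}
{\it Proof.} Where $m>0$, the relation $S_{xt}=S_{tx}$ gives
\begin{multline*}
m(mm_{tt}+m_t^2)-2mm_{xt}\sin\vfi+(\cos^2\vfi+m)\frac{m_{xx}}m\\
=\frac{mm_t+f-m_x\sin\vfi}{1+m}\Big(2mm_t+f+2\frac{m_x}m\sin\vfi\Big)+(2\cos^2\vfi+m)\frac{m_x^2}{m^2}-f\frac{m_x}m\sin\vfi .
\end{multline*}
The left-hand side is elliptic. The right-hand side is at least $-C(|f|+|m_x|/m)^2$.

Let $0<\delta\le1/8$ and define $\omega(t)>0$ by $\omega^2=(t+\delta)-(t+\delta)^{3/2}$. Then $0<\omega\omega'\le\frac12$ and $\omega\,(\omega\omega')'\le-\frac14$. Let $K$ be the maximum of $(x-a)(b-x)m/\omega$ on $[a,b]\times[0,t_*]$. We must bound $K$ independently of $\delta$. This is clear if $K=0$ or if the maximum is attained at $t=t_*$.

Otherwise $G(x)\omega(t)$, where $G=K/((x-a)(b-x))$, touches $m$ from above at an interior point with $m>0$. At this point the equation gives
$$
\tfrac14G^3\le G|G'|+2|G''|/G+C(|f|+|G'|/G)^2 .
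$$
Since $G\ge K$, $|G'|\le G^2/K$ and $|G''|\le4G^3/K^2$, this bounds $K$ in terms of $f$. \qed

\medskip
We now put $t=r^4$, so that $m=r^2k$. Then (\ref{S}) becomes
\begin{equation}\label{Sk}
\begin{gathered}
S_x=\tfrac12k^2+\tfrac14rkk_r+f,\qquad S_r=rW,\\
W=2rk_r\sin\vfi-\frac{4(\cos^2\vfi+r^2k)}{k^2}k_x+4\Big(k+\frac fk\Big)\sin\vfi .
\end{gathered}
\end{equation}
The compatibility condition is $\frac18\big((k^2)_{rr}+\frac5r(k^2)_r\big)=W_x$. A degeneracy of the same type is familiar from the porous medium equation, see \cite{DH}. Here we can remove it by setting $r=|\xi|$ with $\xi\in\bR^6$. We obtain
\begin{equation}\label{seven}
\tfrac14\Div_\xi(k\nabla_\xi k)-\d_xW=0\qquad\hbox{on }\{k>0,\ \xi\ne0\}\subset\bR^7,
\end{equation}
where $rk_r=\xi\cdot\nabla_\xi k$.

This equation has the form $\Div(\mathcal A\nabla k)=\Div\mathcal G$. Where $k$ lies between two positive constants, $\mathcal A$ and $\mathcal G$ are bounded and $\mathcal A$ is uniformly elliptic. The latter holds because
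$$
\frac k4\cdot\frac{4(\cos^2\vfi+r^2k)}{k^2}-r^2\sin^2\vfi\ge\frac{\cos^2\vfi}k .
$$
The axis $\{\xi=0\}$ has zero capacity. Hence, as long as $k$ is bounded, the Caccioppoli inequalities hold for cut-off functions which do not vanish on the axis.

Let $\bar k(x_0)$ be the upper limit of $k$ as $(x,t)\to(x_0,0)$ with $t>0$.

\begin{lemma}\label{lower}
If $m(\cdot,0)=0$ near $x_0$ and $\bar k(x_0)>0$, then $\liminf_{t\to0^+}k(x_0,t)>0$.
\end{lemma}
{\it Proof.} By Lemma \ref{upper}, $\bar k=\bar k(x_0)$ is finite. Let $\tilde k=\max(k,\bar k/4)$ and let $B_\rho\subset\bR^7$ be small balls centered at $(x_0,0)$. For $l\ge\bar k/4$ and a cut-off function $\chi$, equation (\ref{seven}) gives
$$
\int\chi^2|\nabla(k-l)_+|^2\le C\int(k-l)_+^2|\nabla\chi|^2+C\int_{\{k>l\}}\chi^2 .
$$
So De Giorgi's lemma applies to $\tilde k$, see \cite[Chapter 7]{Gi}. With $M_\rho=\sup_{B_\rho}\tilde k$, it says that if $l<M_{2\rho}$ and $|B_\rho\cap\{\tilde k\le l\}|\ge\delta|B_\rho|$, then
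$$
M_{\rho/2}\le M_{2\rho}-c_\delta(M_{2\rho}-l)+C_\delta\rho,\qquad c_\delta>0 .
$$
Since $M_\rho\to\bar k$, the set $\{\tilde k\le l\}$ has density zero at $(x_0,0)$ for every $l<\bar k$.

We return to the variables $(x,r)$. The functions $\tilde k(x_0+\rho x,\rho r)$ on $[-1,1]\times[\frac12,2]$ are bounded in $H^1$ and converge to $\bar k$ in $L^2$. By Fubini's theorem they are uniformly close to $\bar k$ on suitable horizontal and vertical lines. Thus, for every small $\rho$, there is a rectangle
$$
(x_0,\rho)\in\mathcal R\subset(x_0-\rho,x_0+\rho)\times(\rho/2,2\rho)
$$
with $k>3\bar k/4$ on $\d\mathcal R$. We claim that $k\ge\bar k/2$ in $\mathcal R$, which will finish the proof.

For $\bar k/4\le l'<l\le3\bar k/4$ let $\psi=\min((l-k)_+,l-l')$. This is a Lipschitz function with compact support in $\mathcal R$, and $S$ is smooth near the support of $\nabla\psi$. Hence
$$
\int_{\mathcal R}(\psi_rS_x-\psi_xS_r)\,dx\,dr=0,
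$$
even if $k$ has zeros in $\mathcal R$. We insert (\ref{Sk}). The term $\psi_r(\frac12k^2+f)$ is the $r$-derivative of a function of $k$, so its integral is zero. All other terms carry a factor $r$, which is comparable to $\rho$. By ellipticity, $\int|\nabla\psi|^2\le C\int|\nabla\psi|$.

Let $V(l)=|\mathcal R\cap\{k\le l\}|$. The Sobolev and Cauchy--Schwarz inequalities give
$$
(l-l')V(l')^{1/2}\le C\int|\nabla\psi|\le C\,(V(l)-V(l')).
$$
If $V(\bar k/2)>0$, integration of this inequality bounds $V(3\bar k/4)$ from below by a positive constant independent of $\rho$. This is impossible for small $\rho$, because $|\mathcal R|\le3\rho^2$. The claim follows by continuity of $k$. \qed

\begin{lemma}\label{analytic}
If $k$ lies between two positive constants near $(x_0,0)$, then near $x_0$ the curve $\Gamma_0^+$ is an analytic arc of type (ii).
\end{lemma}
{\it Proof.} The axis is removable, so $k$ is an $H^1$ solution of (\ref{seven}) in a ball of $\bR^7$. By the De Giorgi--Nash theorem $k\in C^{0,\gamma}$ for some $\gamma\in(0,1)$. Then Caccioppoli's inequality gives $\int_{B_\rho}|\nabla k|^2\le C\rho^{5+2\gamma}$ for all small balls. By (\ref{Sk}),
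\begin{equation}\label{gradS}
\nabla S=\big(\tfrac12k^2+\tfrac14k\,\xi\cdot\nabla_\xi k+f,\;\xi W\big),
\end{equation}
so $S\in C^{0,\gamma}$ by Morrey's Dirichlet growth lemma.

We have $\sin\vfi=S/(1+|\xi|^2k)$. Thus the coefficients of (\ref{seven}) and (\ref{gradS}) are analytic functions of $(\xi,k,S)$. Applying alternately the Schauder estimates to (\ref{seven}) and formula (\ref{gradS}), we see that $k$ and $S$ are smooth. Equation (\ref{seven}) and the divergence of (\ref{gradS}) form a second order system for $(k,S)$. Its principal symbol is triangular with elliptic diagonal entries. Smooth solutions of analytic elliptic systems are analytic, see \cite{Mo}.

Being radial in $\xi$, the functions $k$ and $\vfi$ are analytic in $x$ and $\varsigma=|\xi|^2=\sqrt t$. So is $h$, because $h_x=\tan\vfi$ and $h_\varsigma=2/(k\cos\vfi)$. Since $h_\varsigma>0$, we can solve $y=h(x,\varsigma^2)$ analytically for $\varsigma=\sqrt u$. \qed

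\medskip
{\it Proof of Theorem \ref{th2}.} Part (a) is Lemma \ref{lines}.

(b) Let $I=\{x\in(-R,R):m(x,0)>0\}$. If $a<b$ belong to $I$, then Lemma \ref{layer} applies with regular levels $t_1<0<t_2$ close to zero. So $I$ is an open interval, possibly empty. Over $I$ the curve $\Gamma_0^+$ is an analytic arc of type (i).

Let $I'$ be the union of $I$ and $\{x\in(-R,R)\setminus\bar I:\bar k(x)>0\}$, and let $J$ be the convex hull of $I'$. Take $a<b$ in $I'$. By Lemma \ref{lower} there is $\delta>0$ such that $u_y\ge\delta\sqrt t$ for $x=a,b$ and small $t>0$. We apply Lemma \ref{layer} with a small regular level $t_2\le\delta^2$ and with regular levels $t_1\to0^+$. We get
$$
m\ge\tfrac12\sqrt{t(t_2-t)}\qquad\hbox{on }[a,b]\times[0,t_2].
$$
Together with Lemma \ref{upper}, this shows that Lemma \ref{analytic} applies at each interior point of $J$ outside $\bar I$.

Outside $\bar J$ we have $\bar k=0$, so $k\to0$ locally uniformly as $t\to0$. By (\ref{curv}) the curvature of $\Gamma_0^+$ equals $f$ there, and the arcs are of type (iii). Only the endpoints of $I$ and $J$ remain. So there are at most four dividing points in the interior of $U$.

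(c) Let the origin belong to $\Gamma_0^+\cap\Gamma_0^-$. The two curves are $C^1$ graphs $h^-\le h^+$, so they are tangent wherever they meet. Suppose that $h^-<h^+$ on $(a,b)\Subset(-R,R)$, with equality at $a$ and $b$. Then $m(\cdot,0)=0$ on $(a,b)$. Formula (\ref{curv}) and its counterpart for $t\to0^-$ give
$$
(\sin\vfi^-)'\le f\le(\sin\vfi^+)' .
$$
So $\sin\vfi^+-\sin\vfi^-$ is nondecreasing and vanishes at $a$ and $b$. Hence $h^+=h^-$ on $(a,b)$, a contradiction.

Near a point lying on just one of the curves $\Gamma^\pm_t$, the interior of $\{u=t\}$ is one side of that curve. Near a common point it is $\{h^-<y<h^+\}$, which has at most two components, each ending in a cusp. This gives the last assertion. \qed

\section{Optimality and an example}

\subsection{A proof of Theorem \ref{th3}}
We take $u=v_c$ from Theorem \ref{saddle}. Let $e(\theta_0)$ be an exceptional point, $X_0=\Phi(e(\theta_0))$ and $b=Q_\theta(0,\theta_0)\neq0$. By (\ref{edge}), $A=0$ and $B=-b/p$ at this point. With $\vartheta=\theta-\theta_0$, Taylor's formula gives
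$$
\Phi(s,\theta)-X_0=b\Big(\frac{\vartheta^2}2-\frac sp\Big)e^\perp(\theta_0)+O(|\vartheta|^3+s|\vartheta|+s^2).
$$
On the curve $s=p\vartheta^2/2$ we thus have $|X-X_0|\le C|\vartheta|^3$. On the same curve $|\nabla u|=(p\vartheta^2/2)^{1/q}$ and $|\si-\si(X_0)|\ge|\vartheta|/2$. This proves the claims about $\alpha_p$ and $1/3$.

The image of the arc $s=0$, $0\le\vartheta\ll1$, lies on a level line. Its normal turns by the angle $\vartheta$ over a distance of order $\vartheta^2$. So the exponent $1/2$ is optimal too. \qed

\subsection{An explicit solution}
For $p=2$ and $f=0$ we have $P=1+\frac32s$, and the saddle is a hodograph solution of the classical kind, cf. \cite{En}, \cite{Cr}. Its facet is bounded by an astroid.

If $|x|^{2/3}+|y|^{2/3}>1$, then there are unique $m>0$ and $(a,b)$ with $a^2+b^2=1$ such that
$$
x=b^3+\tfrac32mb,\qquad y=a^3+\tfrac32ma .
$$
Indeed, for fixed $m\geq0$ these equations determine $a$ and $b$, and $a^2+b^2$ decreases strictly to zero as $m$ grows. We set $u=\frac32m^2ab$ and $\si=(1+m)(a,b)$. Then
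$$
du=m(a\,dx+b\,dy),\qquad \si_1\,dy-\si_2\,dx=\tfrac34\,d\big((1+m)^2(a^2-b^2)\big).
$$
Inside the astroid we set $u=0$ and $\si=(y^{1/3},x^{1/3})$. The flux is continuous and divergence free, and it maps the facet onto the unit disc. Thus $u$ solves (\ref{eq}) in the whole plane. At the cusp $(1,0)$,
$$
|\nabla u(1,y)|\sim\big(\tfrac25|y|\big)^{2/3}\qquad\hbox{as }y\to0 .
$$

\begin{thebibliography}{99}
\bibitem{Br} H. Brezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations, in: Contributions to Nonlinear Functional Analysis, Academic Press, 1971.
\bibitem{Cr} R. V. Craster, Solutions for Herschel--Bulkley flows, Quart. J. Mech. Appl. Math. 48 (1995).
\bibitem{DM} B. Dacorogna, J. Moser, On a partial differential equation involving the Jacobian determinant, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem{DH} P. Daskalopoulos, R. Hamilton, Regularity of the free boundary for the porous medium equation, J. Amer. Math. Soc. 11 (1998).
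\bibitem{DS} D. De Silva, O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. 151 (2010).
\bibitem{DL} G. Duvaut, J.-L. Lions, Inequalities in Mechanics and Physics, Springer, 1976.
\bibitem{En} V. M. Entov, Analogy between equations of plane filtration and equations of longitudinal shear of nonlinearly elastic and plastic solids, J. Appl. Math. Mech. 34 (1970).
\bibitem{FO} R. Finn, R. Osserman, On the Gauss curvature of non-parametric minimal surfaces, J. Analyse Math. 12 (1964).
\bibitem{FS} M. Fuchs, G. Seregin, Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids, Lecture Notes in Math. 1749, Springer, 2000.
\bibitem{GT} Y. Giga, S. Tsubouchi, Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{Gi} E. Giusti, Direct Methods in the Calculus of Variations, World Scientific, 2003.
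\bibitem{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990).
\bibitem{IM} T. Iwaniec, J. Manfredi, Regularity of $p$-harmonic functions on the plane, Rev. Mat. Iberoamericana 5 (1989).
\bibitem{KO} R. Kenyon, A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem{KMR} K. Kielak, P. B. Mucha, P. Rybka, Almost classical solutions to the total variation flow, arXiv:1106.5369.
\bibitem{Mo} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I, Amer. J. Math. 80 (1958).
\bibitem{MM1} P. P. Mosolov, V. P. Miasnikov, Variational methods in the theory of the fluidity of a viscous-plastic medium, J. Appl. Math. Mech. 29 (1965).
\bibitem{MM2} P. P. Mosolov, V. P. Miasnikov, On stagnant flow regions of a viscous-plastic medium in pipes, J. Appl. Math. Mech. 30 (1966).
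\bibitem{Ol} J. G. Oldroyd, Two-dimensional plastic flow of a Bingham solid. A plastic boundary-layer theory for slow motion, Proc. Cambridge Philos. Soc. 43 (1947).
\bibitem{Sp} H. Spohn, Surface dynamics below the roughening transition, J. Phys. I France 3 (1993).
\bibitem{Ta} I. Tamanini, Boundaries of Caccioppoli sets with H\"older-continuous normal vector, J. Reine Angew. Math. 334 (1982).
\bibitem{T1} S. Tsubouchi, Continuous differentiability of a weak solution to very singular elliptic equations involving anisotropic diffusivity, Adv. Calc. Var. 17 (2024), arXiv:2208.14640.
\bibitem{T2} S. Tsubouchi, A weak solution to a perturbed one-Laplace system by $p$-Laplacian is continuously differentiable, Math. Ann. 388 (2024), arXiv:2209.00004.
\bibitem{T3} S. Tsubouchi, Gradient continuity for the parabolic $(1,p)$-Laplace system, arXiv:2503.16808.
\end{thebibliography}

\end{document}
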